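\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\V}{\mathcal V}
\newcommand{\Y}{\mathcal Y}
\newcommand{\II}{\mathcal I}
\newcommand{\Ss}{\mathcal S}
\newcommand{\hT}{\widehat T}
\newcommand{\hX}{\widehat X}
\newcommand{\Err}{\mathrm{Err}}
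\newcommand{\ax}{\mathrm{ax}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title[Blow--up for Adkins--Nappi wave maps]{Finite time blow--up and failure of soliton resolution for a semi--linear Skyrme equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lawrie and Rodriguez proved that a co--rotational Adkins--Nappi map of degree $n$ is global and scatters to the stationary map $Q_n$ as long as its critical norm stays bounded. They conjectured that the bound is unnecessary for smooth data. We disprove this conjecture in every degree by constructing smooth solutions that blow up in finite time. The data can be taken arbitrarily close to $Q_n$ in every Sobolev norm below the critical one, so the regularity in their asymptotic stability theorem is optimal as well. The same construction gives real--valued radial blow--up for the defocusing quintic wave equation on $\R^{1+5}$. The proof uses no computer assistance.
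\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to settle, in the negative, the soliton resolution conjecture for the semi--linear Skyrme model of Adkins and Nappi~\cite{AN}. We show that smooth co--rotational data of any degree can form a singularity in finite time. We begin with some background and then state the result.

Wave maps from $\R^{1+3}$ to $\mathbb S^3$ can blow up, and they have no finite energy solitons. The Skyrme and Adkins--Nappi models add terms to the Lagrangian that are meant to repair both defects. For the co--rotational Skyrme model the repair works: Li~\cite{Li} proved global regularity, and Jeong~\cite{J} recently proved stable soliton resolution for all finite energy data. For the Adkins--Nappi model, Geba and Rajeev~\cite{GR} ruled out concentration of energy, and Geba, Nakanishi and Rajeev~\cite{GNR} proved small data scattering. The large data results, due to Lawrie~\cite{L15} in degree zero and to Lawrie and Rodriguez~\cite{LR} in general, assume a bound on a norm that is not conserved. The reason is that near the origin the equation behaves like
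\begin{equation}\label{quintic}
u_{tt}-\Delta u+u^5=0,\qquad u:\R^{1+5}\to\R,
\end{equation}
which is defocusing but energy super--critical.

Much has been learned lately about such equations. Tao~\cite{Tao} found blow--up for certain defocusing systems. Merle, Rapha\"el, Rodnianski and Szeftel~\cite{MRRS1,MRRS2} obtained blow--up for the defocusing Schr\"odinger equation from imploding solutions of the Euler equations. Shao, Wei and Zhang~\cite{SWZ1,SWZ2} and Buckmaster and Chen~\cite{BC} used relativistic implosions to treat complex--valued solutions of $u_{tt}-\Delta u+|u|^{p-1}u=0$ on $\R^{1+d}$. For real--valued solutions we know of two results. Cadiot, Ionescu and Palasek~\cite{CIP} gave a computer--assisted proof of blow--up for $p=3$, $d\ge9$, for $p=5$, $d\ge7$, and for $p=7$, $d\ge6$. Shao, Wei and Zhang~\cite{SWZ3} proved blow--up for $d\ge4$ and all sufficiently large odd $p$. None of these works covers $(d,p)=(5,5)$, which is the case needed here.

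\subsection{Adkins--Nappi maps}
In co--rotational symmetry the model reduces to
\begin{equation}\label{an}
\psi_{tt}-\psi_{rr}-\frac2r\psi_r+\frac{\sin2\psi}{r^2}+\frac{(\psi-\sin\psi\cos\psi)(1-\cos2\psi)}{r^4}=0
\end{equation}
for the azimuth angle $\psi(t,r)$. We write $\vec\psi=(\psi,\psi_t)$. The conserved energy is
\[
\E(\vec\psi)=\frac12\int_0^\infty\Big(\psi_t^2+\psi_r^2+\frac{2\sin^2\psi}{r^2}+\frac{(\psi-\sin\psi\cos\psi)^2}{r^4}\Big)r^2\,dr .
\]
Finite energy data have degree $n$ if $\psi(0)=0$ and $\psi(\infty)=n\pi$. We call $\psi$ \emph{smooth} if $\psi/r$ is a smooth radial function of $x\in\R^5$, $r=|x|$.

Each degree $n\ge0$ contains a unique stationary solution $\vec Q_n=(Q_n,0)$. It satisfies $Q_n=\beta_nr+O(r^3)$ as $r\to0$, with the corresponding bounds on derivatives~\cite[Theorem 2.1]{LR}. Let $\HH_n$ be the set of degree $n$ data for which the critical norm
\[
\|\vec\psi\|_{\HH_n}:=\|\vec\psi-\vec Q_n\|_{(\dot H^2\times\dot H^1)\cap(\dot H^1\times L^2)(\R^3)}
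\]
is finite. Data in $\HH_n$ have a unique maximal solution $\vec\psi-\vec Q_n\in C([0,T_+);\HH_0)$; see~\cite[Section 4]{LR}.

\begin{thmA}[\cite{L15,LR}]
Let $\vec\psi(0)\in\HH_n$. Then $T_+=\infty$ and $\vec\psi$ scatters to $\vec Q_n$ in each of the following cases:
\begin{itemize}
\item[(a)] $\|\vec\psi(0)\|_{\HH_n}$ is sufficiently small;
\item[(b)] $\sup_{0\le t<T_+}\|\vec\psi(t)\|_{\HH_n}<\infty$.
\end{itemize}
\end{thmA}

\begin{conj}[Soliton resolution, \cite{LR}]\label{conj}
All smooth, compactly supported data of degree $n$ lead to global solutions of~\eqref{an} that scatter to $\vec Q_n$.
\end{conj}

We prove that the conjecture is false.

\begin{thm}[Main Theorem]\label{t:main}
There exist $b\in(0,3-2\sqrt2)$ and $\tau>0$ such that for every $n\ge0$ and every $\eps\in(0,1]$ there are smooth data $(\psi_0,\psi_1)\in\HH_n$ with the following properties.
\begin{itemize}
\item[(a)] The data equal $\vec Q_n$ for $r\ge2\eps\tau$. Moreover $|\E(\psi_0,\psi_1)-\E(\vec Q_n)|\le C_n\eps^2$, and
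\[
\|(\psi_0-Q_n,\psi_1)\|_{H^s\times H^{s-1}(\R^3)}\le C_n\,\eps^{2-s},\qquad 1\le s\le2 .
\]
\item[(b)] The solution of~\eqref{an} is smooth on $[0,T_+)$ and $T_+=\eps\tau<\infty$. As $t\uparrow T_+$,
\[
\liminf\,(T_+-t)^{\frac b2}\|\vec\psi(t)\|_{\HH_n}>0,\qquad
0<\limsup\,(T_+-t)^{\frac{1+b}2}|\psi_r(t,0)|<\infty .
\]
\end{itemize}
\end{thm}

\begin{cor}\label{c:nlw}
For every $d\ge5$ there are real data in $C_c^\infty(\R^d)$, radial if $d=5$, for which the solution of $u_{tt}-\Delta u+u^5=0$ blows up in finite time.
\end{cor}

\begin{rem}
The singularity depends only on the data in $r\le\eps\tau$. We may therefore also take $(\psi_0,\psi_1)=(n\pi,0)$ for large $r$, and Conjecture~\ref{conj} fails in every degree, whichever way compact support is understood. Theorem~\ref{t:main} also shows that both parts of Theorem~A are sharp. The hypothesis in (b) cannot be dropped. In (a), smallness in $\HH_n$ cannot be replaced by smallness in $H^s\times H^{s-1}$ for any $s<2$, even for data in a fixed bounded subset of $\HH_n$.
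\end{rem}

\begin{rem}
We make no claim that the blow--up is stable or generic. We also do not address whether every \emph{global} solution of~\eqref{an} scatters.
\end{rem}

\begin{rem}
The closest earlier work is~\cite{SWZ3}. We use the same leading order ansatz: a rapid anharmonic oscillation, modulated as in Whitham's theory~\cite{Wh}, whose phase is a self--similar relativistic Euler flow. We also use a periodic frame for the linearized oscillator, as is done there. The linearized equation has parametric resonances that grow faster than any power, a phenomenon exploited by Lebeau~\cite{Leb}. In~\cite{SWZ3} this growth is absorbed in analytic norms, under a quantitative condition on the Euler profile that is verified for large $p$. We need no such condition, because we replace the Cauchy problem by a Carleman estimate. This estimate and the positivity argument of Section~\ref{s:pos} are the main new ingredients.
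\end{rem}

\subsection{Outline of the paper}
In Section~\ref{s:phase} we construct an analytic self--similar phase. As in~\cite{MRRS1,SWZ1,BC}, we cross the sonic line by shooting between two consecutive resonances. The sign conditions this requires all follow from one fact: an auxiliary solution has positive derivatives of every order $j\ge2$.

In Section~\ref{s:app} we pass to $\R^{1+5}$ and build an approximate solution whose error vanishes to infinite order at the singular point. A linear ODE lemma used there is proved in Appendix~\ref{a:lin}.

Section~\ref{s:carl} contains the Carleman estimate. To see the idea, consider the model operator $\p_\theta^2+\V(\theta)-\p_y^2$, where $\V$ is the periodic linearized potential and $y$ labels the fluid particles. Its Cauchy problem in $\theta$ is exponentially unstable. However, the spectrum of $-\p_\theta^2-\V$ has a gap just below $0$, so conjugating by $e^{\la y}$ with $\la>0$ small makes the model operator invertible. We prove a variable coefficient version of this by direct multiplier identities.

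In Section~\ref{s:fin} we use duality to solve the linearized equation inside the light cone, with a source term acting outside it. We make that source smooth in $x$ and conclude by a contraction argument.

\section{Self--similar phases}\label{s:phase}

From now on $x\in\R^5$, $r=|x|$ and $Z=r/t$. We reverse time, so that the singularity sits at the vertex $t=0$ of a forward cone. For a function $\Phi$ with timelike gradient we set
\[
\om:=(\Phi_t^2-|\nabla\Phi|^2)^{1/2},\qquad
\M(\Phi):=\om^{-3}\big(\p_t(\om\Phi_t)-\nabla\cdot(\om\nabla\Phi)\big).
\]
The equation $\M(\Phi)=0$ is the irrotational relativistic Euler equation with sound speed $1/\sqrt2$.

\begin{thm}\label{t:phase}
There exist $b\in(0,3-2\sqrt2)$, $Z_0\in(1,2)$, and a positive, radial, real analytic function $\widehat\Phi$ on the closed ball of radius $Z_0$, such that $\Phi_0:=-t^{-b}\widehat\Phi(x/t)$ has the following properties.
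\begin{itemize}
\item[(i)] $\p_t\Phi_0>0$. The function $v(Z):=-\p_r\Phi_0/\p_t\Phi_0$ satisfies $|v|<1$, $Zv<1$, $v'(0)=\frac25(1+b)$, and $v<Z$ for $Z>0$.
\item[(ii)] $\M(\Phi_0)=0$.
\item[(iii)] $(1-Zv)^2-2(Z-v)^2$ has exactly one zero $Z_s$ in $[0,Z_0]$. This zero is simple and $Z_s\in(0,1)$.
\end{itemize}
\end{thm}

We will use the Briot--Bouquet theorem~\cite{Hi}: if $f$ is holomorphic near $(0,0)$, $f(0,0)=0$ and $f_y(0,0)\notin\{1,2,\dots\}$, then $zy'=f(z,y)$ has a unique holomorphic solution with $y(0)=0$, and this solution depends analytically on parameters.

\subsection{Reduction to a planar equation}
In the light cone write $t=\varsigma\cosh\rho$, $r=\varsigma\sinh\rho$, and look for
\[
\Phi_0=-\varsigma^{-b}\exp\Big(-b\int_0^\rho w\Big),\qquad |w|<1 .
\]
Then $\om_0=b\varsigma^{-1}|\Phi_0|\sqrt{1-w^2}$ and $v=\tanh(\rho-\artanh w)$, that is, $w=(Z-v)/(1-Zv)$. The equation $\M(\Phi_0)=0$ reads
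$\varsigma^{-3}\p_\varsigma(\varsigma^5\om_0\p_\varsigma\Phi_0)=\sinh^{-4}\!\rho\;\p_\rho(\sinh^4\!\rho\;\om_0\p_\rho\Phi_0)$, or
\begin{equation}\label{weq}
z\frac{dw}{d\rho}=(1-w^2)F,\qquad z:=1-2w^2,\qquad F:=3-b-bz-4w\coth\rho .
\end{equation}
While $w$ is positive and increasing we regard $F$ as a function of $z$. Differentiating the definition of $F$ and eliminating $\coth\rho$ gives
\begin{equation}\label{Feq}
2(1-z^2)(F^2)'+(2+3z)F^2+R(z)=(p_0+p_1z)F .
\end{equation}
Here $p_0=6(1-b)$, $p_1=6(2-b)$, and
\[
R(z)=z\big((3-b-bz)^2-8(1-z)\big)=z(\de+s_2z+b^2z^2),
\]
with $\de=1-6b+b^2$ and $s_2=8-6b+2b^2$. We take $b$ slightly below $b_*=3-2\sqrt2$, so that $\de>0$ is small. Substitution shows that
\begin{equation}\label{barrier}
F'=1+\frac{(1-b^2)(1+z)}{4(1-z)}>1\qquad\text{wherever }F=z\neq0 .
\end{equation}
Let $F_1<F_1^+$ be the roots of $4\xi^2-p_0\xi+\de$, and put $\kappa=F_1^+/F_1$. Then $0<F_1=O(\de)$, $F_1^+>1.2$, and $\kappa\to\infty$ as $b\uparrow b_*$.

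For a smooth solution of~\eqref{Feq} let $f_j=F^{(j)}(z)/j!$ and $R_j=R^{(j)}(z)/j!$, so that $f_j'=(j+1)f_{j+1}$. Differentiating~\eqref{Feq} $j\ge2$ times gives
\begin{equation}\label{fj}
-4(1-z^2)f_0f_j'+A_jf_j=\Sigma_j,
\end{equation}
where, with $H_j:=\sum_{i=2}^{j-1}f_if_{j+1-i}$,
\begin{align*}
A_j&=p_0+p_1z-4(1-z^2)(j+1)f_1-2(2+3z-4jz)f_0,\\
\Sigma_j&=2(1-z^2)(j+1)H_j+(2+3z-4jz)\sum_{i=1}^{j-1}f_if_{j-i}\\
&\quad-(2j-5)\sum_{i=0}^{j-1}f_if_{j-1-i}-p_1f_{j-1}+R_j .
\end{align*}
At the sonic point $z=0$, with $f_0=0$ and $f_1=F_1$, this is a recursion for formal Taylor coefficients $F_j$:
\begin{equation}\label{rec}
4F_1(\kappa-j)F_j=\Sigma_j^0 .
\end{equation}
The number $\Sigma_j^0$ involves only $F_1,\dots,F_{j-1}$, so it is defined and continuous in $b$ when $j<\kappa+1$. Write $P_j=\sum_{i=1}^jF_iz^i$. If $\kappa$ is not an integer, the Briot--Bouquet theorem applied to $F/z-F_1$ shows that $F_\an:=\sum_{j\ge1} F_jz^j$ converges near $0$, locally uniformly in $b$, and solves~\eqref{Feq}.

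\subsection{Positivity of the Taylor coefficients}\label{s:pos}
Let $z_*=O(\de)$ be the negative zero of $R$ closest to $0$. Since $R'(z_*)<0$, the point $(z_*,0)$ is a saddle of the planar system
\[
\dot z=4(1-z^2)F,\qquad \dot F=(p_0+p_1z)F-(2+3z)F^2-R .
\]
One separatrix has positive slope. The other is an analytic graph $F_\sep(z)$ whose slope at $z_*$ is negative and $O(\de)$.

\begin{lem}\label{l:sep}
For small $\de$, the solution $F_\sep$ extends to $[z_*,0)$, and $z<F_\sep<0$ on $(z_*,0)$. It satisfies $f_j>0$ for all $j\ge2$, and $f_j\to F_j$ as $z\uparrow0$ for $1\le j<\kappa$. Moreover, $\Sigma_j^0>0$ for $6\le j<\kappa+1$.
\end{lem}

\begin{proof}
On $(z_*,0)$ we have $R<0$, so $(F^2)'>0$ when $|F|$ is small. Together with~\eqref{barrier} this gives the first statement. In particular $f_0=O(\de)$. Differentiating~\eqref{Feq} once, we find
\begin{equation}\label{f1}
4(1-z^2)|f_0|f_1'=4(1-z^2)f_1^2-\big(p_0+p_1z-2(2-z)f_0\big)f_1+R_1+3f_0^2-p_1f_0 .
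\end{equation}
The last three terms are $O(\de)$. Hence $\pm C\de$ are barriers for a large constant $C$, and $f_1=O(\de)$. Below, $C$ is independent of $j$ and $\de$.

The coefficient of $f_j'$ in~\eqref{fj} vanishes at $z_*$ and is positive afterwards. So if $A_j>0$, then $f_j$ lies between the infimum and the supremum of $\Sigma_j/A_j$. For $2\le j\le5$ we have $A_j=p_0+O(\de)$. It follows successively that $f_j=c_j+O(\de)$, where, with all coefficients evaluated at $b_*$,
\begin{gather*}
p_0c_2=s_2,\qquad p_0c_3=8c_2^2-p_1c_2+b_*^2,\qquad p_0c_4=20c_2c_3+2c_2^2-p_1c_3,\\
p_0c_5=24c_2c_4+12c_3^2+4c_2c_3-5c_2^2-p_1c_4 .
\end{gather*}
At $b_*$ we have $p_0=12(\sqrt2-1)$, $p_1=6(2\sqrt2-1)$ and $s_2=12(2-\sqrt2)$. Therefore
\[
c_2=\sqrt2,\qquad c_3=\frac{\sqrt2-1}4,\qquad c_4=\frac{11+12\sqrt2}{24},\qquad c_5=\frac{7+5\sqrt2}4 .
\]
Thus $f_2>1.4$, $f_3>0.1$, $f_4>2f_3$ and $f_5>2f_4$.

Now let $j\ge6$, and assume that $f_i>2f_{i-1}$ for $4\le i<j$. Then $f_{j-1-i}\le\frac14f_{j+1-i}$ for $2\le i\le j-4$, and $f_{j-3}f_2\le\frac14f_{j-1}f_2$. Hence
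\[
\sum_{i=2}^{j-3}f_if_{j-1-i}\le\tfrac14H_j,\qquad H_j\ge2f_2f_{j-1}\ge2.8f_{j-1}.
\]
The terms of $\Sigma_j$ that contain $f_0$ or $f_1$ are $O(\de j)f_{j-1}$. The rest of the second sum is nonnegative, $R_j=0$, and $p_1<11$. So
\begin{equation}\label{Sig}
\Sigma_j\ge(1.4j+3)H_j-(11+C\de j)f_{j-1}\ge3jf_{j-1}.
\end{equation}
We also have $A_j\le5+C\de j$. At $z_*$ we have $A_j>0$ and $A_jf_j=\Sigma_j$, so $f_j>2f_{j-1}$ there. At a first zero of $f_j-2f_{j-1}$ we would have $f_j'\le2f_{j-1}'=4jf_{j-1}$. Then~\eqref{fj} would give $\Sigma_j\le(10+C\de j)f_{j-1}$, contradicting~\eqref{Sig}. This closes the induction.

Finally, $|f_0|<|z|$, so the variable $\int dz/|f_0|$ tends to infinity as $z\uparrow0$. In this variable~\eqref{f1} is asymptotically autonomous, with right side tending to $4(f_1-F_1)(f_1-F_1^+)$. Since $f_1$ is small, $f_1\to F_1$. Then $A_j\to4F_1(\kappa-j)$, and~\eqref{fj} gives $f_j\to F_j$ for $j<\kappa$ by induction. The last assertion is the limit of~\eqref{Sig}, since $f_{j-1}\ge f_5>3$.
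\end{proof}

\subsection{Crossing the sonic line}
Applying the Briot--Bouquet theorem to $w/\rho-\frac15(3-2b)$, as a function of $\rho^2$, gives an odd analytic solution $w=\frac15(3-2b)\rho+\cdots$ of~\eqref{weq}. Let $F_\ax$ be the corresponding solution of~\eqref{Feq}. It depends continuously on $b$, and $F_\ax\to\frac15(3-2b)\in(0,1)$ as $z\uparrow1$.

\begin{lem}\label{l:ax}
For small $\de$, the solution $F_\ax$ extends to $(0,1)$ with $0<F_\ax<z$. Moreover $F_\ax=F_1z+O(z^2)$, locally uniformly in $b$.
\end{lem}

\begin{proof}
On $(0,1)$ we have $R>0$, so $(F^2)'<0$ when $F$ is small. With~\eqref{barrier} this gives $0<F_\ax<z$. The quotient $\xi=F_\ax/z\in(0,1)$ satisfies
\[
z\xi'=\frac{F_1^+-\xi}{\xi}\,(\xi-F_1)+O(z/\xi).
\]
The right side is negative when $z$ and $\xi$ are small, so $\xi$ is bounded below as $z\downarrow0$. The coefficient of $\xi-F_1$ is at least $0.2$, and hence $\xi\to F_1$. That coefficient then tends to $\kappa-1>2$, which gives $\xi-F_1=O(z)$.
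\end{proof}

\begin{lem}\label{l:shoot}
For every large integer $k$ there is $b<b_*$ such that $k<\kappa<k+1$ and $F_\ax=F_\an$ for small $z>0$.
\end{lem}

\begin{proof}
Choose a closed interval of $b$ such that $\kappa=k$ and $\kappa=k+1$ at its endpoints, and $k<\kappa<k+1$ in its interior. For $k$ large, $\de$ is small on this interval. Let $m\in\{k,k+1\}$ and $0<|\kappa-m|<\frac12$. Inserting $P_{m-1}$ into~\eqref{Feq} leaves the error $\Sigma_m^0z^m+O(z^{m+1})$. Since $\de/(4F_1^2)=\kappa$, Lemma~\ref{l:ax} shows that $E=F_\ax-P_{m-1}$ solves
\[
E'=\Big(\frac\kappa z+O(1)\Big)E-\frac{\Sigma_m^0}{4F_1}z^{m-1}+O(z^m)
\]
on a fixed interval $(0,z_0]$, uniformly as $\kappa\to m$. Integrating and using~\eqref{rec}, we obtain
\[
(1+O(z))\,z^{-\kappa}E=F_m(z^{m-\kappa}-1)+C_0+O(z^{1/2}).
\]
Evaluating at $z_0$ shows that $C_0$ stays bounded as $\kappa\to m$. Consequently
\[
F_\ax-F_\an=(C_0-F_m+o(1))z^\kappa\qquad\text{as }z\downarrow0 .
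\]
By Lemma~\ref{l:sep} and~\eqref{rec}, $F_k\to+\infty$ as $\kappa\downarrow k$, and $F_{k+1}\to-\infty$ as $\kappa\uparrow k+1$. So each of the two strict inequalities between $F_\ax$ and $F_\an$ holds near $z=0^+$ for some $b$. Distinct solutions do not cross in $\{z>0,F>0\}$, so both conditions are open in $b$. The lemma follows by connectedness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:phase}]
Take $k$ large and \emph{odd}, and $b$ as in Lemma~\ref{l:shoot}. The function $F_\an/z$ is analytic and positive near $0$. So $w$ reaches $1/\sqrt2$ at a finite $\rho_s$, and the equation $w'=(1-w^2)F_\an(z)/z$ continues it analytically, with $w'(\rho_s)>0$. By analyticity~\eqref{weq} continues to hold.

Lemma~\ref{l:sep} and~\eqref{rec} give $F_{k+1}<0$. As $k+1$ is even, $F_\an<P_k$ for small $z<0$. On the other hand, Taylor's formula and $f_{k+1}>0$ give $F_\sep>P_k$ on $[z_*,0)$. Thus for $\rho>\rho_s$ our solution satisfies $F<F_\sep<0$ as long as $z>z_*$. If $z\le z_*$, then $3-b-bz\le4w$, so again $F<0$. Hence $w$ is increasing on $[0,\infty)$, and $w<1$ because $w=1$ is a solution.

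If $w$ had a limit below $1$, then $(z,F)$ would tend to the saddle within $\{z>z_*,F<0\}$. Only $F_\sep$ does so. Therefore $w\to1$ and $(\artanh w)'=F/z\to1$. This implies $1-w=O(e^{-\rho})$, and then $(\artanh w)'=1+O(e^{-\rho})$. So $v$ has a limit in $(-1,1)$ as $Z\uparrow1$.

In terms of $v$, equation~\eqref{weq} is
\[
\big((1-Zv)^2-2(Z-v)^2\big)v'=2(1-v^2)\big((1+b)(1-v^2)-2v(Z^{-1}-v)\big).
\]
This equation is regular at $Z=1$, so $v$ extends analytically to some $[0,Z_0]$. Define $\widehat\Phi$ by $\widehat\Phi(0)=1$ and $\widehat\Phi'/\widehat\Phi=bv/(1-Zv)$. For $Z<1$ this is the phase we started from, so (ii) holds up to $Z_0$ by analyticity. Properties (i) and (iii) hold on $[0,1]$ because $w$ increases from $0$ to $1$ with $w'(\rho_s)>0$. They persist if $Z_0$ is close to $1$.
\end{proof}

\section{An approximate solution}\label{s:app}

\subsection{$5d$ reduction: a reformulation of Theorem~\ref{t:main}}
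Define entire functions $N_3$ and $N_5$ by
\[
N_3(\psi^2)=\frac{\sin2\psi-2\psi}{\psi^3},\qquad N_5(\psi^2)=\frac{(\psi-\sin\psi\cos\psi)(1-\cos2\psi)}{\psi^5},
\]
and note that $N_5(0)=\frac43$. With $\Box=\p_t^2-\Delta_{\R^5}$, consider for $\eps\in[0,1]$ the equation
\begin{equation}\label{ueq}
\Box u+\NN(u)=0,\qquad \NN(u):=\eps u^3N_3(\eps r^2u^2)+u^5N_5(\eps r^2u^2).
\end{equation}
If $\eps>0$ and $u$ is a radial solution, then $\psi=r\eps^{-1/2}u(t/\eps,x/\eps)$ solves~\eqref{an}. If $\eps=0$, then $(4/3)^{1/4}u$ solves~\eqref{quintic}. \emph{All constants below are independent of $\eps\in[0,1]$.}

Let $U(\theta)$ be the periodic solution of
\[
U''+\tfrac43U^5=0,\qquad U(0)=1,\quad U'(0)=0 .
\]
We will deduce Theorem~\ref{t:main} from the following result.

\begin{thm}\label{t:cone}
There exist $\tau>0$ and $Z_1\in(1,Z_0)$ such that for every $\eps\in[0,1]$, equation~\eqref{ueq} has a real, radial, smooth solution $u^\eps$ on $\{0<t\le\tau,\ r\le Z_1t\}$ with
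\begin{equation}\label{asym}
u^\eps=\om_0^{1/2}\big(U(\Phi_0)+o(1)\big)\qquad\text{uniformly as }t\downarrow0 .
\end{equation}
Each derivative of $u^\eps$ at $t=\tau$ is bounded uniformly in $\eps$.
\end{thm}

\subsection{The WKB expansion}
Put $\V=\frac{20}3U^4$ and $K=\p_\theta^2+\V$. The kernel of $K$ is spanned by $U'$ and $\theta U'+\frac12U$. Their Wronskian is
\begin{equation}\label{D}
D:=\tfrac32U'^2-\tfrac12UU''=\tfrac23 .
\end{equation}
The second solution is not periodic. So for periodic $g$, the equation $Kf=g$ has a periodic solution if and only if $g$ is orthogonal to $U'$ over a period.

Let $\Omega_{t_0}=\{0<t<t_0,\ r<Z_0t\}$, with $t_0\le1$ small. We consider functions of $(t,x,\theta)$ that are radial in $x$ and periodic in $\theta$. We write $f\in S^\ga$ if $|\p_{t,x}^\alpha\p_\theta^jf|\lesssim t^{\ga-|\alpha|}$ on $\Omega_{t_0}$ for all $\alpha$ and $j$. We write $f\in\A^\ga$ if for every $N$, modulo $S^N$, $f$ is a finite sum of terms
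\[
t^{\ga'}(\log t)^jg(x/t,\theta),\qquad \ga'\ge\ga .
\]
Here $g$ is real analytic up to $Z=Z_0$ and polynomial in $\eps$. Note that $\A^\ga\subset S^{\ga'}$ for $\ga'<\ga$.

Let $\M'$ be the linearization of $\M$ at $\Phi_0$. The next lemma is proved in Appendix~\ref{a:lin}.

\begin{lem}\label{l:lin}
Let $\ga\in\R$ and $j\ge0$, and let $g$ be radial and analytic on the closed ball of radius $Z_0$. Then $\M'\varphi=t^{\ga+2b}(\log t)^jg(x/t)$ has a solution $\varphi=t^\ga\sum_{i}(\log t)^ig_i(x/t)$, where the sum is finite and the $g_i$ are radial and analytic on the same ball.
\end{lem}

\begin{prop}\label{p:app}
There exist $\Phi(t,x)$ and $V(t,x,\theta)$, with $\Phi-\Phi_0\in\A^b$ and $V-U\in S^{2b}$, such that $u_a:=\om^{1/2}V(t,x,\Phi)$ has the following properties. The error $\RR_a:=\Box u_a+\NN(u_a)$ and all its derivatives are $O(t^N)$ for every $N$, and
\begin{equation}\label{pot}
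\NN'(u_a)=\om^2\V(\Phi)+O(t^{-2}).
\end{equation}
\end{prop}

\begin{proof}
Let $T=\om^{-2}(\Phi_t\p_t-\nabla\Phi\cdot\nabla)$. The chain rule gives $\RR_a=\om^{5/2}\RR(\Phi,V)|_{\theta=\Phi}$, where
\begin{align*}
\RR(\Phi,V)&=V_{\theta\theta}+\tfrac43V^5+\M(\Phi)V_\theta+2TV_\theta+\om^{-5/2}\Box(\om^{1/2}V)\\
&\quad+\eps\om^{-1}V^3N_3(\eps r^2\om V^2)+V^5\big(N_5(\eps r^2\om V^2)-\tfrac43\big).
\end{align*}
In this formula $T$ and $\Box$ act at fixed $\theta$.

Suppose that $\Phi-\Phi_0\in\A^b$ and $V-U\in\A^{2b}$. Then $\om/\om_0-1\in\A^{2b}$ and $\M(\Phi)\in\A^{3b}$. Since $\om_0\simeq t^{-1-b}$, the operators $T$ and $\om^{-5/2}\Box\,\om^{1/2}$ raise the order by $b$ and $2b$ respectively. The second line of the formula lies in $\A^{1-b}\subset\A^{3b}$.

Let $\dot V\in\A^\ga$ and $\dot\Phi\in\A^{\ga-2b}$, where either $\ga\ge3b$, or $\ga=2b$ and $\dot\Phi=0$. We claim that
\begin{equation}\label{step}
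\RR(\Phi+\dot\Phi,V+\dot V)-\RR(\Phi,V)-K\dot V-(\M'\dot\Phi)U'\in\A^{\ga+b}.
\end{equation}
Indeed, $\dot\Phi$ changes $\om$ and $T$ by relative amounts in $\A^{\ga-b}$. Apart from $\M$, these enter only terms of order at least $2b$. The change in $\M$ is $\M'\dot\Phi\in\A^\ga$, up to an error in $\A^{\ga+2b}$. Every contribution of $\dot V$ other than $K\dot V$ gains at least $b$.

We start from $\RR(\Phi_0,U)=(\om_0^{-5/2}\Box\om_0^{1/2})U+\A^{3b}$. As $U$ is orthogonal to $U'$, the first term is removed by a homogeneous $\dot V\in S^{2b}$, with no logarithm. Now $\RR\in\A^{3b}$.

Suppose inductively that $\RR\in\A^\ga$ with $\ga\ge3b$. Write the finitely many terms of order less than $\ga+b$ as $\RR_1U'+\RR_2$, with $\RR_1$ independent of $\theta$ and $\RR_2$ orthogonal to $U'$. Solve $K\dot V=-\RR_2$, and solve $\M'\dot\Phi=-\RR_1$ by Lemma~\ref{l:lin}. By~\eqref{step}, the new residual lies in $\A^{\ga+b}$. Summing the corrections asymptotically, by Borel's lemma, we obtain $\Phi$ and $V$ with $\RR\in S^N$ for every $N$.

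Finally, $\NN'(u_a)=\frac{20}3u_a^4+O(r^2u_a^6+u_a^2)$ and $u_a^4=\om^2(U^4(\Phi)+O(t^{2b}))$. This gives~\eqref{pot}.
\end{proof}

\section{A Carleman estimate}\label{s:carl}

Let $L=\Box+\NN'(u_a)$ and $a=\frac15(3-2b)$. We say that $M\in C^\infty([0,\infty))$ is \emph{admissible} if it increases to infinity, $1\le M(\xi)\le1+\sqrt\xi$, and its derivatives of positive order are bounded. Such a function can grow as slowly as we like. Given $M$, define
\[
\vartheta(s)=\exp\Big(-\int_0^{\log(1/s)}M\Big)\ \ (0<s\le1),\qquad \vartheta(s)=0\ \ (s\le0),
\]
and
\[
\Theta(s)=\int_0^s\vartheta,\qquad \varpi(t)=t\,\vartheta(t^a)^{1/2}.
\]
For each $j$, the function $t^{-j}\varpi(t)$ is increasing near $0$ and tends to $0$. Writing $M$ for $M(\log\frac1s)$, we have, for each $k$, as $s\downarrow0$,
\begin{equation}\label{theta}
\vartheta^{(k)}(s)=(1+o(1))(M/s)^k\vartheta(s),\qquad \Theta(s)=(1+o(1))(s/M)\vartheta(s).
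\end{equation}
In particular $\Theta,\Theta',\dots,\Theta^{(4)}$ are nonnegative and nondecreasing on some interval $(-\infty,s_0)$, $s_0>0$.

\begin{thm}\label{t:carl}
For every admissible $M$ there is $t_0>0$ such that all real radial $\phi\in C_c^\infty(\Omega_{t_0})$ satisfy
\[
\|\varpi\phi\|_{L^2(\R^{1+5})}\le C\|t^{-1}\varpi L\phi\|_{L^2(\R^{1+5})}.
\]
\end{thm}

\subsection{The comoving frame}
In this section we work in the variables $(t,r)$, $r>0$, and all integrals are taken against $\om^2\,dt\,dr$. We use the classes $S^\ga$ for odd as well as even functions of $r$. Let
\[
T=\om^{-2}(\Phi_t\p_t-\Phi_r\p_r),\qquad X=\om^{-2}(\Phi_t\p_r-\Phi_r\p_t).
\]
Then $T\Phi=1$ and $X\Phi=0$, and both fields map $S^\ga$ to $S^{\ga+b}$. Since $[T,X]\Phi=0$, we have $[T,X]=eX$ with $e\in S^b$. We also have $\om^{-1}\le Xr\lesssim\om^{-1}$ and $|Tr|\lesssim t^br$.

For a vector field $Y$ let $\widehat Y=Y+\frac12\dv Y$. This operator is skew--symmetric. Moreover $[\widehat Y,f]=Yf$, and $[\widehat Y_1,\widehat Y_2]$ is the operator associated with $[Y_1,Y_2]$. Put $\chi=r^2\phi$. From $(T\chi)^2-(X\chi)^2=\om^{-2}(\chi_t^2-\chi_r^2)$ and~\eqref{pot} we get
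\begin{equation}\label{P}
\om^{-2}r^2L\phi=P\chi+O(t^{2b})\chi,\qquad P:=\hT^2+\V(\Phi)-\hX^2+q,\qquad q:=\frac2{\om^2r^2}.
\end{equation}
Since $\chi$ vanishes to second order at $r=0$, no boundary terms arise below.

For a smooth function $n$ let $B_n=n\hX+\frac12Xn$. This is the skew--symmetric operator associated with $nX$, and \emph{it commutes with all functions of $\Phi$}. Also $[\hT,B_n]=B_{Tn+en}$ and $[\hX,B_n]=B_{Xn}$. Hence
\begin{equation}\label{mor}
\int P\chi\,B_n\chi=\int\Big((Xn)|\hX\chi|^2-\tfrac14(X^3n)\chi^2-\tfrac12n(Xq)\chi^2\Big)-\int\hT\chi\,B_{Tn+en}\chi .
\end{equation}
The oscillating potential does not appear on the right side.

From here on $U$ and its derivatives are evaluated at $\Phi$. Define $\alpha$ and $\beta$ by
\[
\chi=\alpha U'+\tfrac12\beta U,\qquad \hT\chi=\alpha U''+\tfrac32\beta U' .
\]
By~\eqref{D}, $|\alpha|\lesssim|\chi|+|\hT\chi|$ and $D\beta=U'\hT\chi-U''\chi$. With $\widehat K=\hT^2+\V(\Phi)$, variation of constants gives
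\begin{equation}\label{ab}
\hT\alpha=\beta-\frac U{2D}\widehat K\chi,\qquad \hT\beta=\frac{U'}D\widehat K\chi .
\end{equation}

\subsection{The multiplier}
Since $\M(\Phi_0)=0$, the form $r^4\om_0(\p_t\Phi_0\,dr+\p_r\Phi_0\,dt)$ is closed. It is homogeneous of degree $5a$. By Euler's identity it therefore equals $(5a)^{-1}d(y^5)$, where
\[
y:=r\big(\om_0\,\p_t\Phi_0\,(1-v/Z)\big)^{1/5}.
\]
By Theorem~\ref{t:phase}(i), $y/r\in S^{a-1}$ and $y\simeq t^{a-1}r$. For the phase $\Phi_0$, the formula for $d(y^5)$ gives $Ty=0$ and $Xy\simeq t^{a+b}$. For the corrected phase we thus have
\[
Xy\simeq t^{a+b},\qquad |Ty|\lesssim t^{2b}y .
\]
Let $\sigma=|\Phi|^{-a/b}\simeq t^a$. Then $X\sigma=0$ and $|T\sigma|\lesssim t^{a+b}$.

Let $\eta>0$ be a small constant, to be fixed at the end. \emph{In the rest of this section $C$ is independent of $\eta$, and $o(1)$ refers to $t_0\to0$ with $\eta$ fixed.} Set $s_\pm=\eta\sigma\pm y$ and $\vartheta_\pm=\vartheta(s_\pm)$, and define
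\[
m=\Theta(s_+)-\Theta(s_-),\qquad \mu=Xm=(Xy)(\vartheta_++\vartheta_-),\qquad \la=\frac{M(\log\frac1{s_+})}{s_+}\,Xy .
\]
As $\eta t^a\lesssim s_+\lesssim t^a$, we have $t^b=o(\la)$ and $\la=o(1)$. Also $|T\la|+|X\la|=o(\la^2)$.

We now estimate derivatives of $m$. A derivative falling on $\Theta^{(k)}(s_\pm)$ produces a factor $Xs_\pm=\pm Xy$ or $Ts_\pm=O(\eta Xy)$. A derivative falling on a coefficient gains $t^b=o(\la)$. So by~\eqref{theta}, for any product $\mathsf Y$ of $k\le4$ factors from $\{T,X\}$,
\begin{equation}\label{mb}
|\mathsf Ym|\le C\la^{k-1}\mu,\qquad\text{and}\qquad|\mathsf Ym|\le C\eta\la^{k-1}\mu\ \text{ if $T$ is a factor.}
\end{equation}
In the same way,
\[
X\mu=(Xy)^2(\vartheta_+'-\vartheta_-')+o(\la\mu),\qquad X^2\mu=(Xy)^3(\vartheta_+''+\vartheta_-'')+o(\la^2\mu).
\]
We have $0\le\vartheta_-'\le\vartheta_+'$ and $(\vartheta_+')^2=(1+o(1))\vartheta_+\vartheta_+''$. It follows that the functions
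\[
\nu:=\frac{X\mu}{2\mu},\qquad \Lambda:=\frac{X^2\mu}{4\mu}-\nu^2
\]
satisfy
\begin{equation}\label{convex}
\Lambda\ge-o(\la^2),\qquad \Lambda+\nu^2\ge\tfrac19\la^2,\qquad|\nu|\le C\la .
\end{equation}

Finally let $m_1=Tm+em$. By~\eqref{mb}, $|\mathsf Ym_1|\le C\eta\la^k\mu$ for $k\le3$. We have
\[
Tm=\eta(T\sigma)(\vartheta_+-\vartheta_-)+(Ty)(\vartheta_++\vartheta_-),
\]
and $\vartheta_+-\vartheta_-\le2y\vartheta_+'$, $m\le2y\vartheta_+$. So $|m_1|\le C\la y\vartheta_+\le C\la\mu\,\om r$. Since $|Xq|\le Cq/(\om r)$, this gives
\begin{equation}\label{m1q}
|m_1Xq|\le C\la\mu q .
\end{equation}

\subsection{Proof of Theorem~\ref{t:carl}}
Let
\[
\II^2=\int\mu\big(|\hX\chi|^2+\beta^2+q\chi^2+\la^2\chi^2+\la^2|\hT\chi|^2\big),\qquad \Ss^2=\int\mu\la^{-2}|P\chi|^2 .
\]
We write $\Err$ for any quantity bounded by $C\eta\II^2+C\II\Ss$. For small $t_0$ this includes all terms that are $o(\II^2)$. We will show that $\II^2\le\Err$.

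\smallskip\noindent\emph{Step 1: the cross term.} We claim that
\begin{equation}\label{cross}
\int\hT\chi\,B_{m_1}\chi=\Err .
\end{equation}
Let $\langle U'^2\rangle$ be the mean of $U'^2$, and let $g_0$ be periodic with $g_0'=1-U'^2/\langle U'^2\rangle$. Apply~\eqref{mor} with $n=g_0(\Phi)m_1$. The left side is $O(\II\Ss)$. The first integral on the right is $o(\II^2)$, by~\eqref{mb} and~\eqref{m1q}. Moreover $Tn+en=g_0'm_1+g_0m_2$, where $m_2=Tm_1+em_1$ satisfies
\[
|B_{m_2}\chi|\le C\eta\la\mu(|\hX\chi|+\la|\chi|).
\]
Therefore $\int g_0'\,\hT\chi\,B_{m_1}\chi=\Err$. Next, $U'U''B_{m_1}$ is skew--symmetric, so
\[
\int U'^2\,\hT\chi\,B_{m_1}\chi=\int U'(D\beta+U''\chi)B_{m_1}\chi=D\int U'\beta\,B_{m_1}\chi=\Err .
\]
The last step uses $|B_{m_1}\chi|\le C\eta\mu(|\hX\chi|+\la|\chi|)$. Since $g_0'+U'^2/\langle U'^2\rangle=1$, the claim follows.

\smallskip\noindent\emph{Step 2: the Morawetz identity.} Put $\Xi=\hX\chi+\nu\chi=\mu^{-1/2}\hX(\mu^{1/2}\chi)$. An integration by parts gives
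\[
\int\Big(\mu|\hX\chi|^2-\tfrac14(X^2\mu)\chi^2\Big)=\int\mu(\Xi^2+\Lambda\chi^2).
\]
Since $m\ge0$ and $Xr>0$, we also have
\[
-\tfrac12mXq=mq\Big(\frac{Xr}r+\frac{X\om}\om\Big)\ge-Ct^bmq\ge-o(\mu q).
\]
So~\eqref{mor} with $n=m$, together with~\eqref{cross}, gives $\int\mu(\Xi^2+\Lambda\chi^2)\le\Err$. By~\eqref{convex},
\begin{equation}\label{est1}
\int\mu\,\Xi^2\le\Err,\qquad\int\mu\Lambda\chi^2\le\Err .
\end{equation}
Next, integrate the inequality $-X\big((\om r)^{-1}\big)\ge\frac14q-Ct^{2b}$ against $\mu\chi^2$. Integrating by parts and using Cauchy--Schwarz, we obtain the Hardy bound
\begin{equation}\label{est2}
\int\mu q\chi^2\le C\int\mu\,\Xi^2+C\int t^{2b}\mu\chi^2\le\Err .
\end{equation}

\smallskip\noindent\emph{Step 3: the spectral gap.} Let
\[
\Pi=\tfrac12\beta U-\alpha U'=\beta U-\chi=g_1\chi+g_2\hT\chi,\qquad g_1=-1-\frac{UU''}D,\quad g_2=\frac{UU'}D .
\]
We have $\int\mu(\beta\hT\alpha+\alpha\hT\beta)=-\int(T\mu)\alpha\beta$ and $|T\mu|\le C\eta\la\mu$. So~\eqref{ab} gives
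\[
D\int\mu\beta^2=\int\mu\,\Pi\,\widehat K\chi+\Err=\int\mu\,\Pi\,(\hX^2\chi-q\chi)+\Err .
\]
Set
\[
\Gamma:=-g_1+\tfrac12g_2'=1+\frac{3UU''+U'^2}{2D}.
\]
Since $UU''\le0$, \eqref{D} shows that $\Gamma\le\frac43$.

We integrate by parts in $X$. Where the derivative falls on $\mu$ we use $\Pi=\beta U-\chi$, and elsewhere we use $\Pi=g_1\chi+g_2\hT\chi$. This gives
\[
\int\mu\,\Pi\,\hX^2\chi=\int(X\mu)(\chi-\beta U)\hX\chi-\int\mu g_1|\hX\chi|^2-\int\mu g_2\,\hX\chi\,\hX\hT\chi .
\]
The term containing $\beta$ is $o(\II^2)$, because $X\mu=o(\mu)$. In the last term we write $\hX\hT=\hT\hX-B_e$ and integrate by parts in $T$. It then equals $\frac12\int\mu g_2'|\hX\chi|^2+o(\II^2)$. In the same way, since $|Tq|\lesssim t^bq$, we have $-\int\mu q\chi\Pi=\int\mu\Gamma q\chi^2+o(\II^2)$. Using~\eqref{est2}, we conclude that
\[
D\int\mu\beta^2\le\int\mu\Big(\tfrac43|\hX\chi|^2+2\nu\chi\hX\chi\Big)+\Err .
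\]
In terms of $\Xi$ the bracket equals
\[
\tfrac43\Xi^2-\tfrac23\nu\chi\Xi-\tfrac23\nu^2\chi^2\le\tfrac53\Xi^2-\tfrac13\nu^2\chi^2 .
\]
By~\eqref{est1} we arrive at
\begin{equation}\label{est3}
\int\mu(\beta^2+\nu^2\chi^2)\le\Err .
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.} By~\eqref{convex}, \eqref{est1} and~\eqref{est3}, $\int\mu\la^2\chi^2\le\Err$. Since $\hX\chi=\Xi-\nu\chi$, also $\int\mu|\hX\chi|^2\le\Err$. Pairing $P\chi$ with $\mu\la^2\chi$ and using $\la=o(1)$ gives
\[
\int\mu\la^2|\hT\chi|^2=\int\mu\la^2\V\chi^2+\Err\le\Err .
\]
Thus $\II^2\le C\eta\II^2+C\II\Ss$. We fix $\eta$ small, then $t_0$ small, and obtain $\II\le C\Ss$.

The remainder in~\eqref{P} contributes $o(\II)$ to $\Ss$, because $t^b=o(\la)$. Hence
\[
\iint\mu(\la\om)^2\phi^2\,dx\,dt\le C\iint\mu(\la\om)^{-2}|L\phi|^2\,dx\,dt .
\]
For small $t$ we have $\la\om\ge1$. Since $s_+\simeq t^a$ and $M(\xi)\le1+\sqrt\xi$, we also have $\mu=t^{a+b+o(1)}\vartheta(t^a)$. So $\varpi\le\mu^{1/2}\le t^{-1}\varpi$, and the theorem follows. \qed

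\section{Construction of the blow--up solution}\label{s:fin}

Fix $1<Z_1<Z_2<Z_3<Z_0$. Let $\zeta$ be a smooth function of $Z$ that equals $1$ for $Z\le Z_3$ and is supported in $Z<Z_0$. Put $W=\zeta\NN'(u_a)$.

We first choose the weight. By Proposition~\ref{p:app} there are $c_s>0$ such that $c_s\|\zeta\RR_a(t)\|_{H^s}\le2^{-s}t^s$ for all integers $s\ge0$ and all $\eps$. The sum over $s$ of these quantities is $O(t^N)$ for every $N$. So if the admissible function $M$ grows slowly enough, then
\begin{equation}\label{res}
\|\zeta\RR_a(t)\|_{H^s}\le C_s\varpi(t)\qquad\text{for all }s .
\end{equation}
We fix such an $M$, and take $t_0$ from Theorem~\ref{t:carl}.

\subsection{Linear solvability}
For integers $s$ and $j$, let $\Y^{s,j}$ be the space of real radial distributions with
\[
\|f\|_{s,j}:=\|t^j\varpi^{-1}f\|_{L^2((0,t_0);H^s(\R^5))}<\infty .
\]
Let $Gf(t)=\int_0^t|\nabla|^{-1}\sin((t-t')|\nabla|)f(t')\,dt'$. Since $t^{-j}\varpi$ is increasing near $0$,
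\begin{equation}\label{G}
\|Gf(t)\|_{H^{s+1}}+\|\p_tGf(t)\|_{H^s}\le C_j\,t^{-j}\varpi(t)\|f\|_{s,j}.
\end{equation}
Each derivative of $W$ is bounded by a power of $1/t$. So multiplication by $W$ maps $\Y^{s,j}$ to $\Y^{s,j+j_s}$, with $j_s$ independent of $j$.

\begin{prop}\label{p:solve}
There is a linear map $f\mapsto\phi[f]$, defined on $\Y^{0,0}$, such that
\[
(\Box+W)\phi[f]=f\qquad\text{in }\{0<t<t_0,\ r<\tfrac12(Z_1+Z_2)t\}.
\]
Moreover, for all $s\ge0$ and $j$ there is $j'$ such that
\begin{equation}\label{reg}
\|\phi[f](t)\|_{H^{s+1}}\le C\,t^{-j'}\varpi(t)\big(\|f\|_{0,0}+\|f\|_{s,j}\big).
\end{equation}
\end{prop}

\begin{proof}
We use the classical duality argument~\cite{Ho}. By Theorem~\ref{t:carl} and the Riesz theorem, there is a bounded linear map $f\mapsto\phi_0$ from $\Y^{0,0}$ to $\Y^{0,1}$ with $L\phi_0=f$ in $\Omega_{t_0}$. Let $\zeta_1(Z)$ equal $1$ for $Z\le Z_2$ and be supported in $Z<Z_3$. Then $\phi_1=\zeta_1\phi_0$ solves $(\Box+W)\phi_1=f+\p_tg+\tilde g$ on $(0,t_0)\times\R^5$, where
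\[
g=2\phi_0\,\p_t\zeta_1\in\Y^{0,2},\qquad \tilde g=(\zeta_1-1)f-2\nabla\cdot(\phi_0\nabla\zeta_1)-\phi_0\Box\zeta_1\in\Y^{-1,3}.
\]
Both $g$ and $\tilde g$ are supported in $Z\ge Z_2$. All of these functions vanish rapidly at $t=0$, so uniqueness for the free wave equation gives
\[
\phi_1=\p_tGg+G\tilde g+G(f-W\phi_1).
\]

The sources $g$ and $\tilde g$ are rough, so we regularize them. Let $J$ be convolution in $x$ with a smooth radial mollifier supported in $|x|\le\varrho t^N$. Here $N\ge1$ is large, and $\varrho<\frac12(Z_2-Z_1)$ is small. Then $J$ maps $\Y^{s,j}$ to $\Y^{s+k,j+kN}$ for every $k\ge0$, and $\|(1-J)g\|_{s-1,j-N}\le C\varrho\|g\|_{s,j}$. Put
\[
h=\p_tG(Jg)+G(J\tilde g),\qquad h'=\p_tG(g-Jg)+G(\tilde g-J\tilde g).
\]
Then $\Box h=0$ for $r<\frac12(Z_1+Z_2)t$. By~\eqref{G}, $\|h'\|_{-1,3-N}\le C_N\varrho\|f\|_{0,0}$, and for every $s$ there is $j'$ with
\[
\|h(t)\|_{H^s}\le Ct^{-j'}\varpi(t)\|f\|_{0,0}.
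\]
The function $\phi=\phi_1-h'+GWh'$ satisfies
\[
\phi=h+G(f+\mathcal Kf-W\phi),\qquad \mathcal Kf:=WGWh' .
\]
If $N$ is large, $\mathcal K$ maps $\Y^{0,0}$ to itself with norm at most $C_N\varrho$. We choose $\varrho$ so that this norm is at most $\frac12$, and apply the construction to $(1+\mathcal K)^{-1}f$ in place of $f$.

This gives $\phi=\phi[f]\in\Y^{-1,3}$ with $\phi=h+G(f-W\phi)$, and the equation follows. By~\eqref{G}, each use of this identity gains one derivative at the cost of a power of $t$. This proves~\eqref{reg}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:cone}}
Let $\mathcal Q(\phi)=\zeta\big(\NN(u_a+\phi)-\NN(u_a)-\NN'(u_a)\phi\big)$. The function $ru_a$ is bounded, and each derivative of $u_a$ is bounded by a power of $1/t$. Recall that $H^3(\R^5)\subset L^\infty$ is an algebra. For $\phi$ and $\tilde\phi$ in the unit ball of $H^3$, Moser's estimates give
\begin{align}
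\|\mathcal Q(\phi)-\mathcal Q(\tilde\phi)\|_{H^3}&\le Ct^{-C}\big(\|\phi\|_{H^3}+\|\tilde\phi\|_{H^3}\big)\|\phi-\tilde\phi\|_{H^3},\label{Q1}\\
\|\mathcal Q(\phi)\|_{H^s}&\le C_st^{-C_s}\|\phi\|_{H^s},\qquad s\ge3 .\label{Q2}
\end{align}
For $0<\tau<t_0/2$ consider the map
\[
f\longmapsto-\mathbf 1_{\{t<2\tau\}}\zeta\RR_a-\mathcal Q(\phi[f])
\]
on a ball of radius $\varrho_0$ about the origin in $\Y^{3,0}$. By~\eqref{res}, the first term has norm at most $C\tau^{1/2}$. By~\eqref{reg} and~\eqref{Q1}, the second has Lipschitz constant at most $C\varrho_0$, because $t^{-j}\varpi$ is bounded for every $j$. Choosing $\varrho_0$ small and then $\tau$ small, we obtain a fixed point $f$. Let $\phi=\phi[f]$.

Using~\eqref{res}, \eqref{reg} and~\eqref{Q2} repeatedly, we find that $\|\phi(t)\|_{H^s}\le C_st^{-C_s}\varpi(t)$ for every $s$. The function $u^\eps=u_a+\phi$ solves~\eqref{ueq} in $\{0<t<2\tau,\ r<\frac12(Z_1+Z_2)t\}$. It is smooth in $x$, and the equation makes it smooth in $t$, with bounds independent of $\eps$. Finally, \eqref{asym} holds because $\phi$, $\Phi-\Phi_0$, $V-U$ and $\om/\om_0-1$ all tend to $0$. \qed

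\subsection{Proof of Theorem~\ref{t:main} and of Corollary~\ref{c:nlw}}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\eps\in(0,1]$. The function
\[
\psi_c(t,r)=r\eps^{-1/2}u^\eps(\tau-t/\eps,r/\eps)
\]
is a smooth solution of~\eqref{an} for $0\le t<\eps\tau$ and $r\le Z_1(\eps\tau-t)$. Let $\zeta_2$ be smooth, equal to $1$ on $[0,1]$, and supported in $[0,Z_1)$. Define
\[
(\psi_0,\psi_1)=\vec Q_n+\zeta_2\Big(\frac r{\eps\tau}\Big)\big(\vec\psi_c(0)-\vec Q_n\big).
\]
These data are smooth and have degree $n$. By Theorem~\ref{t:cone} and the expansion of $Q_n$ at the origin, on $r\le Z_1\eps\tau$ we have
\[
\Big|\nabla^k\frac{\psi_0-Q_n}r\Big|\lesssim\eps^{-\frac12-k},\qquad\Big|\nabla^k\frac{\psi_1}r\Big|\lesssim\eps^{-\frac32-k},\qquad k\le2 .
\]
Integration gives the energy bound in (a) and the norm bound for $s=1,2$. The remaining values of $s$ follow by interpolation.

Let $\psi$ be the smooth solution with these data, and let $T_*$ be its lifespan. By the standard local theory~\cite{So}, $\psi$ can be continued as long as $\psi/r$ is bounded. By finite speed of propagation, $\psi=Q_n$ for $r\ge2\eps\tau+t$, and $\psi=\psi_c$ for $r\le\eps\tau-t$.

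Conservation of energy bounds $\psi$ uniformly, since
\[
\tfrac12(\psi^2-\sin^2\psi)=\int_0^r\psi_r(\psi-\sin\psi\cos\psi)\,dr'\le\E(\vec\psi).
\]
If $T_*<\eps\tau$, then $\psi/r$ would be bounded up to time $T_*$ both inside and outside the cone $r\le\eps\tau-t$, which is impossible. Hence $\psi$ is smooth on $[0,\eps\tau)$. By uniqueness it is the $\HH_n$ solution on that interval.

We have $\Phi_0(t,0)=-t^{-b}$ and $\om_0(t,0)=bt^{-1-b}$, so~\eqref{asym} gives the statement about $\psi_r(t,0)$ at time $\eps\tau$. Since $v'(0)>0$, we have $|\p_r\Phi_0|\simeq t^{-1-b}$ on some range $Z\in[Z',2Z']\subset(0,1)$. For small $t$, therefore, $|U(\Phi_0)|\ge\frac12$ on a fixed proportion of the ball $r\le t$. It follows that
\[
\|u^\eps(t)\|_{L^{10}(|x|\le t)}\gtrsim t^{-b/2}.
\]
The norm $\|\vec\psi\|_{\HH_n}$ controls $\|(\psi-Q_n)/r\|_{\dot H^2(\R^5)}$, see~\cite[Section 3.1]{LR}, and $\dot H^2(\R^5)\subset L^{10}$. Thus $\|\vec\psi(t)\|_{\HH_n}\ge c_\eps(\eps\tau-t)^{-b/2}$ for $t$ near $\eps\tau$, with $c_\eps>0$. In particular $T_+=\eps\tau$, and (b) is proved.
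\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:nlw}]
The function $(4/3)^{1/4}u^0(\tau-t,x)$ solves~\eqref{quintic} in a backward light cone and is unbounded along its axis. If $d>5$, extend it so that it is constant in the remaining variables. Cut off its data outside the ball of radius $\tau$. By finite speed of propagation, the resulting solution cannot remain smooth up to and including time $\tau$.
\end{proof}

\appendix
\section{The linearized modulation equation}\label{a:lin}

Here we prove Lemma~\ref{l:lin}. The use of logarithms to handle resonances follows~\cite{SWZ2}.

\begin{proof}[Proof of Lemma~\ref{l:lin}]
Let $T_0$ and $X_0$ be the frame of Section~\ref{s:carl} for the phase $\Phi_0$. The operator $\M'$ has homogeneous analytic coefficients. Its principal part is $\om_0^{-2}\Box+T_0^2$, which on radial functions is $2T_0^2-X_0^2$. The fields $T_0$ and $X_0$ are the same positive multiple of $\p_t+v\p_r$ and $\p_r+v\p_t$. So for $\ga\in\mathbb C$, the equation $\M'(t^\ga f(Z))=t^{\ga+2b}g$ becomes
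\begin{equation}\label{ode}
\big(2(Z-v)^2-(1-Zv)^2\big)f''+(\ell_0-2\ga\ell_1)f'+\ell_2f=\ell_3g .
\end{equation}
Here $\ell_1=2(Z-v)+v(1-Zv)$, and $\ell_0+4/Z$ is odd and analytic. The functions $\ell_2$ and $\ell_3$ are even and analytic in $Z$, and $\ell_2$ is polynomial in $\ga$.

By Theorem~\ref{t:phase}(iii), the only singular points of~\eqref{ode} in $[0,Z_0]$ are the regular singular points $0$ and $Z_s$. The exponents at $0$ are $0$ and $-3$. The exponents at $Z_s$ are $0$ and an affine function $s(\ga)$. This function is not constant, since $\ell_1=(1-Zv)(\sqrt2+v)>0$ at $Z_s$.

The method of Frobenius now gives two families of solutions of~\eqref{ode}. The first, $\tilde f_0+c_0f_0$, is even and analytic on $[0,Z_s)$ and entire in $\ga$. The second, $\tilde f_1+c_1f_1$, is analytic on $(0,Z_0]$ and meromorphic in $\ga$, with poles only where $s(\ga)$ is a positive integer. Here $f_0$ and $f_1$ solve the homogeneous equation, with $f_0(0)=f_1(Z_s)=1$.

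We claim that the Wronskian of $f_0$ and $f_1$, at a fixed point of $(0,Z_s)$, does not vanish identically in $\ga$. Suppose it vanishes at a real $\ga$ that is not a pole. Then $\varphi=t^\ga f_0(x/t)$ extends to a nonzero smooth solution of $\M'\varphi=0$ on $Z\le Z_0$. The sound cones of $\M'$ lie inside the light cones, so the surfaces $t=\mathrm{const}$ and $Z=Z_0$ are spacelike for $\M'$. The energy inequality with multiplier $T_0$, applied from $t=1$ towards $t=0$, gives
\[
\int_{r<Z_0t}\big(|\nabla_{t,x}\varphi|^2+t^{-2}\varphi^2\big)\,dx\le Ct^{-C}\int_{r<Z_0}\big(|\nabla_{t,x}\varphi|^2+\varphi^2\big)\Big|_{t=1}dx,
\]
with $C$ independent of $\ga$. The left side is a nonzero multiple of $t^{2\ga+3}$. This is impossible when $\ga$ is very negative, and the claim follows.

By Cramer's rule we can match the two families. This gives a solution $f_\ga$ of~\eqref{ode} that is even and analytic on $[0,Z_0]$ and meromorphic in $\ga$. For real $\ga_0$, the real part of
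\[
\frac{j!}{2\pi i}\oint\frac{t^\ga f_\ga(x/t)}{(\ga-\ga_0)^{j+1}}\,d\ga,
\]
taken over a small circle around $\ga_0$, has the required form and solves $\M'\varphi=t^{\ga_0+2b}(\log t)^jg$.
\end{proof}

\end{document}
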